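\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem*{quest}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Burn}{Burn}

\title{\normalsize\bf EQUIVARIANT STABLE HOMOTOPY THEORY\\ DOES NOT DETERMINE THE GROUP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
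\maketitle

\begin{abstract}
For every odd prime $p$ and every sufficiently large prime $q\equiv 1 \bmod p$, we construct non-isomorphic groups $G$ and $H$ of order $p^aq^b$ whose $\infty$-categories of genuine equivariant spectra are equivalent. The equivalence is $t$-exact and preserves the free orbit. Hence $G$ and $H$ have equivalent categories of Mackey functors, equivalent spherical group rings and isomorphic integral group rings. In particular, the isomorphism problem for integral group rings has a negative answer for groups of odd order.
\end{abstract}

\section{Introduction}
\setcounter{subsection}{1}

A stable homotopy theory is called \emph{rigid} if it can be rebuilt from its triangulated homotopy category. Schwede \cite{Sch07} proved that the homotopy theory of spectra is rigid. Patchkoria \cite{Pat16} proved a $2$-local version of this theorem for the homotopy theory $\Sp_G$ of genuine $G$-spectra, where $G$ is any finite group. In his theorem the group is part of the data. The models are enriched over $G$-spaces, and the triangulated equivalence has to respect the conjugations, restrictions and transfers between the stable orbits. One would like to know how much of this data is intrinsic, and the first thing to ask for is the group itself.

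\begin{quest}
Suppose that $\Sp_G$ and $\Sp_H$ are equivalent stable $\infty$-categories. Are the finite groups $G$ and $H$ isomorphic?
\end{quest}

Several algebraic invariants of a group are known not to determine it. Th\'evenaz \cite{The88} found non-isomorphic groups with isomorphic Burnside rings. Hertweck \cite{Her01} found non-isomorphic groups of order $2^{21}97^{28}$ with isomorphic integral group rings, and so settled the isomorphism problem that goes back to Higman \cite{Hig40}. But $\Sp_G$ holds much more information than these rings. It has one stratum for every conjugacy class of subgroups $K$, this stratum consists of the modules over the spherical group ring of the Weyl group of $K$, and the strata are glued by Tate constructions. We show that all of this is still not enough.

\begin{theo}\label{main}
Let $p$ be an odd prime and $q>p^{42}$ a prime with $q\equiv 1\bmod p$. There are non-isomorphic groups $G$ and $H$ of the same order $p^aq^b$ and a $t$-exact equivalence of stable $\infty$-categories
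$$\Psi\colon \Sp_G\longrightarrow \Sp_H\qquad\text{with}\qquad \Psi(\Sigma^\infty_+G)\simeq\Sigma^\infty_+H.$$
\end{theo}

The theorem is integral: nothing is localized or completed. It shows that the conjugation maps of the free orbit, which are prescribed in \cite{Pat16}, cannot be recovered even from the full homotopy theory together with that orbit. We make no claim about smash products or about the images of the other orbits. Passing to hearts and to endomorphisms of the free orbit gives

\begin{coro}\label{cor}
The non-isomorphic groups $G$ and $H$ of odd order have

{\rm(i)} triangulated equivalent equivariant stable homotopy categories;

{\rm(ii)} equivalent categories of Mackey functors over $\Z$;

{\rm(iii)} equivalent spherical group rings $\bS[G]\simeq\bS[H]$, as associative ring spectra;

{\rm(iv)} isomorphic integral group rings $\Z G\cong\Z H$.
\end{coro}

To our knowledge, (iv) is the first counterexample of odd order to the isomorphism problem. Hertweck's construction starts from a counterexample to the normalizer problem, and groups of odd order provide none \cite{JM87}. Our proof of (iv) uses no homotopy theory and is contained in Sections \ref{groups} and \ref{rings}. By \cite{RS87}, groups as in Theorem \ref{main} cannot be nilpotent.

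The proof has a group theoretic part and a homotopy theoretic part. The group $G=Q\rtimes P$ is a semidirect product of a $q$-group and a $p$-group, and it has a quotient $\Gamma\cong(\Z/p)^3$. We obtain $H$ by twisting the multiplication of $G$ with a $2$-cocycle $c$ on $\Gamma$. This cocycle lies in a normal subgroup $N_0$ which is a free module over every proper subgroup of $\Gamma$. So over proper subgroups of $\Gamma$, the groups $G$ and $H$ are isomorphic in an essentially unique way.

If we invert $q$, or localize at $q$, then $\Sp_G$ splits into many factors. Most of them are induced from a proper subgroup of $\Gamma$ and do not see $c$. Away from $q$, the remaining factors are matched using an isomorphism between the Sylow $p$-subgroups. At $q$, they are matched using $G/N_0=H/N_0$. No isomorphism of groups does both jobs, but the two resulting equivalences agree rationally and can be glued.

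Several ingredients come from earlier work. Patching isomorphisms of group rings prime by prime, and the role of class-preserving automorphisms in this, are due to Roggenkamp, Scott and Zimmermann \cite{Sco92,RZ95} and to Hertweck, whose groups also have the shape $Q\rtimes P$. Modules that are free over all proper subgroups without being free are familiar from Carlson's rank varieties \cite{Car83}. The idea of prescribing the automorphisms of a $q$-group is that of Bryant and Kov\'acs \cite{BK78}. Our splittings follow the block theory of Mackey functors \cite{TW95,Bou03,BD20}.

Section \ref{prel} collects facts about splittings of $\Sp_G$. Section \ref{groups} constructs the groups and shows that they are not isomorphic, and Section \ref{rings} compares their group rings. The two local equivalences are built in Sections \ref{away} and \ref{atq} and glued in Section \ref{final}.

\section{Preliminaries}\label{prel}

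\subsection{Equivariant spectra}

All groups are finite, and $k$ denotes a subring of $\Q$. We write $\Sp_G^k$ for the $\infty$-category of genuine $G$-spectra whose homotopy groups are $k$-modules. It has the standard $t$-structure, with heart the Mackey functors over $k$. For $K\le G$, the Weyl group $W_GK=N_G(K)/K$ acts on the geometric fixed points $\Phi^KX$. We say that $X$ is \emph{supported on} a set $\cK$ of subgroups if $\Phi^KX=0$ for $K\notin\cK$. It is \emph{free} if it is supported on the trivial subgroup. We use the following standard facts \cite{LMS,Gla}.

\medskip
(a) The functors $\Phi^K$ jointly detect equivalences and connectivity. For a homomorphism $f$ one has $\Phi^Kf^*X\simeq\Phi^{f(K)}X$. For $L\le G$ one has
$$\Phi^K\ind_L^GX\simeq\bigoplus_{gL\in(G/L)^K}\Phi^{g^{-1}Kg}X.$$

(b) The functor $\Phi^K$ is an equivalence from the $G$-spectra supported on the conjugacy class of $K$ to the modules over $\bS[W_GK]$.

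\subsection{Idempotents}

The \emph{crossed Burnside ring} $\Burn^c(G)$ is the Grothendieck ring of finite $G$-sets $T$ with an equivariant map $|-|\colon T\to G$, where $G$ acts on itself by conjugation. The Burnside ring is the subring where $|-|$ is trivial. For $K\le G$, the \emph{mark} of $T$ is
$$\sum_{s\in T^K}|s|\in\Z[C_G(K)].$$
The marks are ring homomorphisms and are jointly injective \cite{OY01}. We write $f^K$ for the mark of an element $f$.

This ring acts on the homotopy category of $\Sp_G$ by natural endomorphisms \cite[Chapter 7]{BD20}. The set $T$ acts by the composite $X\to T_+\wedge X\to T_+\wedge X\to X$ of the transfer, the map $(s,x)\mapsto(s,|s|x)$ and the projection. So $f$ acts on $\pi_*\Phi^KX$ as $f^K$. An idempotent $f\in\Burn^c(G)\otimes k$ therefore defines a direct factor $f\Sp_G^k$. It consists of those $X$ for which every $f^K$ acts as the identity on $\pi_*\Phi^KX$.

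We need two kinds of idempotents. Let $\cK$ be a conjugation invariant set of subgroups. Assume that $K\in\cK\Leftrightarrow K'\in\cK$ whenever $K\lhd K'$ has index a prime that is not invertible in $k$. By Dress's theorem \cite{Dre69}, there is an idempotent $\varepsilon_\cK$ with mark $1$ on $\cK$ and $0$ elsewhere.

Next, for a group $J$ whose order is invertible in $k$, put $\widehat J=|J|^{-1}\sum_{j\in J}j$. If $J$ is normal in $G$, then the conjugation $G$-set $J$ has invertible marks $|C_J(K)|$. It is thus a unit of $\Burn(G)\otimes k$. Dividing the inclusion $J\to G$ by this unit gives an idempotent $e_J$ with marks
$$e_J^K=\widehat{C_J(K)}.$$

\subsection{Induction and inflation}

Let $L\le G$ and let $f\in\Burn^c(L)\otimes k$ be an idempotent. For $K\le G$ and $gL\in(G/L)^K$, put $f^K_g=g\,f^{g^{-1}Kg}g^{-1}$. The induced element $\ind f$ has marks $\sum_gf^K_g$.

\begin{lem}\label{indlem}
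Suppose that $f^K_gf^K_{g'}=0$ for all $K$ and all distinct $gL,g'L\in(G/L)^K$. Then $\ind f$ is idempotent, and $\ind_L^G\colon f\Sp^k_L\to(\ind f)\Sp_G^k$ is a $t$-exact equivalence.
\end{lem}

\begin{proof}
The marks of $\ind f$ are sums of orthogonal idempotents. Let $X\in f\Sp_L^k$. The element $f_g^K$ is the identity on the summand of $\pi_*\Phi^K\ind X$ indexed by $gL$. By orthogonality it is zero on the other summands. Hence $\ind X$ lies in the stated factor, and the unit $X\to f\res\ind X$ is an equivalence. For $X'$ in that factor, the counit $\ind(f\res X')\to X'$ induces the isomorphism
$$\bigoplus_gf_g^K\pi_*\Phi^KX'\longrightarrow\pi_*\Phi^KX'.$$
The $t$-exactness follows from (a).
\end{proof}

\begin{lem}\label{inflem}
Let $f\colon D\to G$ be surjective, with kernel $Y$ of order invertible in $k$. Let $\cK$ be a set of subgroups of $D$ for which $\varepsilon_\cK$ is defined. Suppose that members of $\cK$ with the same image in $G$ are conjugate under $Y$. Then $X\mapsto\varepsilon_\cK f^*X$ is a $t$-exact equivalence from the objects of $\Sp^k_G$ supported on $f(\cK)$ to those $X'\in\varepsilon_\cK\Sp_D^k$ for which $N_Y(K)$ acts trivially on $\pi_*\Phi^KX'$ for all $K\in\cK$.
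\end{lem}

\begin{proof}
The right adjoint is $X'\mapsto X'^Y$. Let $\bar K\le G$ and $D'=f^{-1}(\bar K)$. Let $\widetilde E$ be the pointed $\bar K$-space with $\bar K$-fixed points $S^0$ and all other fixed points contractible. The projection formula gives
$$\Phi^{\bar K}(X'^Y)\simeq(f^*\widetilde E\wedge X')^{D'}.$$
The $D'$-spectrum $f^*\widetilde E\wedge X'$ is supported on the members of $\cK$ with image $\bar K$. If there are none, it vanishes. Otherwise they form a single conjugacy class $(K)$, with Weyl group $W=N_Y(K)/(K\cap Y)$ in $D'$. Under (b), the object $\varepsilon_\cK f^*\widetilde E$ corresponds to the $k$-local sphere with trivial action. Therefore $\Phi^{\bar K}(X'^Y)\simeq(\Phi^KX')^{hW}$.

So $X'^Y$ is supported on $f(\cK)$, and on $\pi_*\Phi^K$ the counit is the inclusion of the $N_Y(K)$-invariants. The counit is thus an equivalence exactly on the stated subcategory, which contains the image of our functor. By (a) the functor is conservative, so the unit is an equivalence as well. The $t$-exactness again follows from (a).
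\end{proof}

\section{The groups}\label{groups}

\subsection{Modules of polynomials}

Let $\F$ be the field with $p^3$ elements and $\Gamma$ its additive group. Let $\cO$ be the ring of functions $\Gamma\to\F$, on which $\Gamma$ acts by translation. It is a free $\F\Gamma$-module of rank one. Write $x,y,t\in\cO$ for the functions $\gamma\mapsto\gamma,\gamma^p,\gamma^{p^2}$. The monomials $x^iy^jt^l$ with $0\le i,j,l<p$ form a basis, and $\gamma$ acts by
$$x\mapsto x+\gamma,\qquad y\mapsto y+\gamma^p,\qquad t\mapsto t+\gamma^{p^2}.$$
Define submodules $N_0\subset N\subset M_0\subset M\subset\cO$ by
\begin{align*}
N_0&=\{\text{$t$-degree}\le p-3\},& M_0&=N+t^{p-1}\{\text{polynomials in $x,y$ of degree}\le1\},\\
N&=\{\text{$t$-degree}\le p-2\},& M&=N+t^{p-1}\{\text{polynomials in $x,y$ of degree}\le2\}.
\end{align*}
Let $I\subset\F_p\Gamma$ be the augmentation ideal.

\begin{lem}\label{free}
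Let $\Delta<\Gamma$ be a proper subgroup. Then $N_0$ and $N/N_0$ are free over $\F_p\Delta$, and $N_0^\Delta\subset I\cdot N^\Delta$.
\end{lem}

\begin{proof}
Each layer of the filtration by $t$-degree is isomorphic to the module of polynomials in $x$ of degree less than $p^2$. If $|\Delta|=p^2$, then restriction of functions identifies this module with $\Fun(\Delta,\F)$, which is free. Every proper subgroup lies in one of order $p^2$, so the first claim follows.

The formal derivative $\partial/\partial t$ is a nilpotent $\F\Gamma$-linear endomorphism of $\cO$. It is therefore multiplication by an element of $\F\otimes I$. It maps $N$ onto $N_0$. Invariants of free modules are norms, so it also maps $N^\Delta$ onto $N_0^\Delta$.
\end{proof}

Consider the integral polynomial $C(u,v)=((u+v)^p-u^p-v^p)/p$, and put
$$c(\gamma,\delta)=C(\gamma^{p^2},\delta^{p^2})\in\F\subset N_0,\qquad m(\gamma)=C(t,\gamma^{p^2})\in M_0.$$
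The cocycle identity for $C$ shows that $c$ is a normalized $2$-cocycle, and that
\begin{equation}\label{dm}
m(\gamma)+\gamma m(\delta)-m(\gamma+\delta)=c(\gamma,\delta),\qquad m(\gamma)\equiv\gamma^{p^2}t^{p-1}\bmod N.
\end{equation}
A \emph{trivialization} on a proper subgroup $\Delta$ is a cochain $n\colon\Delta\to N_0$ with $\partial n=c|_\Delta$. By Lemma \ref{free}, trivializations exist, and any two of them differ by a coboundary.

\begin{lem}\label{local}
For every trivialization $n$ on $\Delta$, there is $b\in M_0$ with $m(\gamma)-n(\gamma)=\gamma b-b$ for all $\gamma\in\Delta$.
\end{lem}

\begin{proof}
It suffices to treat one $n$, and we may assume $|\Delta|=p^2$. The polynomial $\prod_{\delta\in\Delta}(x-\delta)$ is additive. So there are $\lambda,\lambda'\in\F$ with $\gamma^{p^2}=\lambda\gamma+\lambda'\gamma^p$ on $\Delta$. Put $b_1=(\lambda x+\lambda'y)t^{p-1}$. On $\Delta$, the cochain $m-\partial b_1$ takes values in $N$ and is a cocycle modulo $N_0$. Since $N/N_0$ is free, there is $b_2\in N$ such that $m-\partial(b_1+b_2)$ takes values in $N_0$. This is a trivialization.
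\end{proof}

\subsection{The $p$-group}

Translation fixes $xy^2t^{p-1}$ modulo $M$. Hence
$$S=\{(\varphi,\gamma)\in\cO\rtimes\Gamma\mid\varphi\in\gamma\,xy^2t^{p-1}+M\}$$
is a subgroup of $\cO\rtimes\Gamma$, and it is an extension of $\Gamma$ by $M$. Put $B=S/N$, a group of order $p^{21}$. Let $Z\subset M_0/N$ be the central subgroup $\F_p\cdot t^{p-1}$ of $B$. For an element $g$ of any group over $\Gamma$, we write $\bar g$ for its image in $\Gamma$.

\begin{lem}\label{frattini}
If $K\le B$ maps onto $\Gamma$, then $[K,K]$ contains $M_0/N$, and in particular $Z$.
\end{lem}

\begin{proof}
We drop the factor $t^{p-1}$. The group $[K,K]$ is a $\Gamma$-submodule of $M/N$. The commutator of $(\varphi,\gamma)$ and $(\psi,\delta)$ is
$$(\gamma-1)\psi-(\delta-1)\varphi=2(\delta\gamma^p-\gamma\delta^p)\,xy+(\text{degree}\le1).$$
The elements $\delta\gamma^p-\gamma\delta^p$ span $\F$ over $\F_p$. Indeed, for $\lambda\ne0$ the trace of $\lambda(\delta\gamma^p-\gamma\delta^p)$ is a nonzero polynomial of degree less than $p^3$ in each variable.

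So for every $\lambda\in\F$, the group $[K,K]$ contains an element $\lambda xy+(\text{degree}\le1)$. Applying $\gamma-1$ gives $\lambda(\gamma y+\gamma^px)$ plus a constant. Taking $\gamma=1\in\F$ and applying the same operator again gives the constant $2\lambda$. The vectors $(\gamma,\gamma^p)$ span $\F^2$ over $\F$, and the claim follows.
\end{proof}

We now enlarge $S$ so that $N$ consists of products of commutators in the kernel of the map to $\Gamma$. This serves only to remove a class group obstruction in Section \ref{rings}. Let
$$E=\Fun(\Gamma,N)\times\Fun(\Gamma,\F_p)\times N,$$
with the product
$$(f,h,n)(f',h',n')=\Big(f+f',\ h+h',\ n+n'+\sum_\gamma h(\gamma)f'(\gamma)\Big).$$
The group $\Gamma$ acts on $E$ diagonally. The center and the commutator subgroup of $E$ both equal $N$, and $E/N$ is a free $\F_p\Gamma$-module.

Let $S$ act on $E$ through $\Gamma$. Define $P$ to be the quotient of $E\rtimes S$ which identifies the two copies of $N$. There is a surjection $\pi\colon P\to B$ with kernel $E$. The kernel of $P\to\Gamma$ is $P_0=EM$, and its center is $M$.

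By \eqref{dm}, the formula $\alpha(g)=m(\bar g)g$ defines an automorphism of $B$.

\begin{lem}\label{nolift}
There is no automorphism $\beta$ of $P$ with $\pi\beta=\alpha\pi$.
\end{lem}

\begin{proof}
Such a $\beta$ induces the identity on $\Gamma$, so it preserves $P_0$ and $M$. In $P/M=(E/N)\rtimes\Gamma$, all complements are conjugate. After composing $\beta$ with conjugation by an element of $E$, we may thus assume $\beta(S)=S$. On $S$ write $\beta(g)=d(g)g$. Then $d\colon S\to M$ is a $1$-cocycle with $d(g)\equiv m(\bar g)\bmod N$.

The restriction of $d$ to $M$ is $\F_p\Gamma$-linear. Since $\cO$ is injective, this restriction extends to an $\F_p\Gamma$-linear endomorphism $\kappa$ of $\cO$. Every such endomorphism has the form
$$\kappa(\varphi)=r_0\varphi+r_1\varphi^p+r_2\varphi^{p^2},\qquad r_i\in\F\Gamma.$$
The cocycle $(\varphi,\gamma)\mapsto d(\varphi,\gamma)-\kappa(\varphi)$ vanishes on $M$, so it comes from $\Gamma$. As $H^1(\Gamma;\cO)=0$, it equals $\gamma\psi-\psi$ for some $\psi\in\cO$.

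We evaluate on $(\gamma\,xy^2t^{p-1},\gamma)$ and reduce modulo $N$. The $p^2$-th power of $xy^2t^{p-1}$ is $tx^2y^{p-1}$, which lies in $N$. So the term with $r_2$ disappears. Taking the coefficient of $t^{p-1}$ and setting $x=y=0$, we obtain
$$\gamma^{p^2}=\lambda_0\gamma+\lambda_1\gamma^p+\psi_0(\gamma)-\psi_0(0)\qquad\text{for all }\gamma\in\F,$$
where $\lambda_0,\lambda_1$ are constants and $\psi_0$ is a polynomial of degree less than $p^2$. This is impossible in a field with $p^3$ elements.
\end{proof}

\subsection{The $q$-group}

Choose a faithful character $\chi\colon Z\to\F_q^\times$, and let $V$ be the induced representation of $B$. It is faithful of dimension $p^{20}$, and $Z$ acts on it by $\chi$. For the hyperplanes $\omega\subset V$, choose positive integers $k_\omega$ such that $k_\omega=k_{\omega'}$ exactly when $\omega$ and $\omega'$ lie in the same $B$-orbit. Put
$$V'_\omega=(V/\omega)^{\oplus k_\omega},\qquad V'=\bigoplus_\omega V'_\omega,\qquad V''=\bigoplus_\omega(V/\omega)\otimes V'_\omega.$$
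The projections $V\to V/\omega$ define a $B$-equivariant bilinear map $V\times V'\to V''$, written $(v,v')\mapsto v\cdot v'$. Let $Q=V\times V'\times V''$, with the product
$$(v,v',v'')(w,w',w'')=(v+w,\ v'+w',\ v''+w''+v\cdot w').$$
This is a group of exponent $q$ whose center and commutator subgroup are $V''$. The group $B$ acts on it, and $Z$ acts on the three factors by $\chi$, $\chi$ and $\chi^2$. Since $p$ is odd and the action is coprime, we get:
\begin{equation}\label{fpf}
\text{$Z$ fixes no nontrivial element of any $Z$-invariant subquotient of $Q$.}
\end{equation}

\begin{lem}\label{rigid}
Every automorphism $\theta$ of $Q$ preserves $V'\times V''$, and it acts on the quotient $V$ as a scalar multiple of an element of $B$.
\end{lem}

\begin{proof}
Define the rank of $(v,v')\in Q/V''$ to be the dimension of the space of its commutators with $Q$. If $v\neq0$, then at least two hyperplanes miss $v$, and the rank is at least two. If $v=0$, the rank is the codimension of the intersection of those $\omega$ for which $v'$ has a nonzero component.

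So the elements of rank one are the nonzero elements of the subspaces $V'_\omega$. Hence $\theta$ permutes these subspaces and induces a map $\theta_V$ on $V$. The centralizer of $V'_\omega$ in $Q$ has image $\omega$ in $V$. Comparing dimensions, we see that $\theta_V(\omega)$ lies in the $B$-orbit of $\omega$ for every $\omega$.

The dual of $V$ is therefore the union of the eigenspaces of the transposes of the maps $b^{-1}\theta_V$, $b\in B$. There are at most $p^{41}<q$ such eigenspaces. So one of them is the whole space.
\end{proof}

\subsection{The groups $G$ and $H$}

Let $G=Q\rtimes P$, where $P$ acts through $\pi$. The values of $c$ are central in $G$. Let $H$ be the set $G$ with the product
$$g*h=c(\bar g,\bar h)\,gh.$$
Any subgroup $L\le G$ containing $N_0$ is also a subgroup of $H$, which we denote by $L_c$. Thus $H=Q\rtimes P_c$, and $\pi\colon P_c\to B$ is still a homomorphism. By \eqref{dm}, the map
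$$\mu\colon P_c\longrightarrow P,\qquad \mu(g)=m(\bar g)g,$$
is an isomorphism, and $\pi\mu=\alpha\pi$.

\begin{prop}\label{noniso}
The groups $G$ and $H$ are not isomorphic.
\end{prop}

\begin{proof}
An isomorphism $G\to H$ restricts to an automorphism $\theta$ of $Q$. By Sylow's theorem, we may assume that it also restricts to an isomorphism $\beta\colon P\to P_c$. On $V$ we then have $\theta_V\pi(g)\theta_V^{-1}=\pi\beta(g)$. By Lemma \ref{rigid} and the faithfulness of $V$, we can change $\beta$ by an inner automorphism so that $\pi\beta=\pi$. Then $\mu\beta$ contradicts Lemma \ref{nolift}.
\end{proof}

We will argue by induction over the following subquotients, of which $G$ is one.

\begin{defi}
A \emph{section} is a group $G'=Q'\rtimes P'$, where $E\le P'\le P$, the group $P'$ maps onto $\Gamma$, and $Q'$ is a $P'$-invariant subquotient of $Q$. We write $H'$ for its twist by $c$. For $\Delta\le\Gamma$, we write $G'_\Delta$ and $H'_\Delta$ for the preimages of $\Delta$.
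\end{defi}

By Lemma \ref{frattini}, $P'$ contains $M_0$. The groups $G'_0$ and $H'_0$ are equal, their center contains $N$, and $G'$ and $H'$ act on them by the same conjugation maps.

For $\Delta$ proper, call an isomorphism $\iota\colon H'_\Delta\to G'_\Delta$ \emph{admissible} if it is the identity on $G'_0$ and the identity modulo $N_0$. These are exactly the maps $h\mapsto n(\bar h)h$ for trivializations $n$. This gives

\begin{lem}\label{adm}
Admissible isomorphisms exist, and any two differ by conjugation by an element of $N_0$. Their restrictions to smaller $\Delta$ are admissible. If $\iota$ is admissible and $g\in G'$, then conjugation by $g^{-1}$ in $H'$, followed by $\iota$, followed by conjugation by $g$ in $G'$, is admissible.\qed
\end{lem}

\begin{lem}\label{stab}
{\rm(i)} Let $G'$ be a section, $Y$ the center of $Q'$ and $J<Y$ a subgroup of index $q$. Then $N_{G'}(J)$ does not map onto $\Gamma$.

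{\rm(ii)} Let $\Delta$ be proper, and let $J<N^\Delta$ be a subgroup of index $p$ which does not contain $N_0^\Delta$. Then $N_G(J)$ does not map onto $\Gamma$.
\end{lem}

\begin{proof}
In (i), the normalizer acts on $Y/J$ through an abelian group. If it mapped onto $\Gamma$, then $Z$ would act trivially on $Y/J$ by Lemma \ref{frattini}. This contradicts \eqref{fpf}. In (ii), a $\Gamma$-invariant subgroup of index $p$ contains $I\cdot N^\Delta$, so Lemma \ref{free} applies.
\end{proof}

\section{The group rings}\label{rings}

From now on, $\Lambda_1=\Z[1/q]$ and $\Lambda_2=\Z_{(q)}$. Note that $p$ is invertible in $\Lambda_2$.

\subsection{Two local isomorphisms}

Consider the idempotents $f_J=\widehat J-\widehat Y$ in the following two cases.

\medskip
(1) $Y$ is $V''$ or $Q$, and $J<Y$ has index $q$. These are orthogonal central idempotents of $\Lambda_1Q$ with sum $1-\widehat Q$. Let $\Omega_1$ be the set of their $G_0$-orbit sums.

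(2) $Y=N$, and $J<N$ has index $p$ and does not contain $N_0$. These are orthogonal idempotents of $\Lambda_2N$ with sum $1-\widehat N_0$. Let $\Omega_2$ be the set of them.

\medskip
So $\Omega_i$ is a $\Gamma$-set of orthogonal central idempotents of $\Lambda_iG_0$. It has no fixed points, by Lemma \ref{stab} applied to $G$ and $G/V''$. By Shapiro's lemma and Lemma \ref{free}, there are cochains
$$n_i\colon\Gamma\to\Fun(\Omega_i,N_0)\qquad\text{with}\qquad\partial n_i=c.$$
We regard a function $n\colon\Omega_i\to N_0$ as the element $\sum_f n(f)f$ of $\Lambda_iG_0$, and put
$$z_1(\gamma)=m(\gamma)\widehat Q+n_1(\gamma),\qquad z_2(\gamma)=\widehat N_0+n_2(\gamma).$$
These are central units of $\Lambda_iG_0$, and $\partial z_i=c$ in multiplicative notation. Therefore
$$\varphi_i\colon\Lambda_iH\longrightarrow\Lambda_iG,\qquad \varphi_i(h)=z_i(\bar h)h,$$
are isomorphisms of rings.

We record how they act on modules. Let $L=N_G(J)$, and let $f\in\Omega_i$ be the element containing $f_J$. Then $\gamma\mapsto n_i(\gamma)(f)$ is a trivialization on the image of $L$ in $\Gamma$. Let $\iota$ be the corresponding admissible isomorphism. If $X$ is a $\Lambda_iG$-module on which $f$ and its conjugates sum to the identity, then naturally
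\begin{equation}\label{modules}
X\cong\ind_L^G(f_JX),\qquad \varphi_i^*X\cong\ind_{L_c}^H\iota^*(f_JX).
\end{equation}
On $G/Q$-modules, $\varphi_1^*$ is $\mu^*$. On $G/N_0$-modules, $\varphi_2^*$ comes from the equality $G/N_0=H/N_0$.

\subsection{Patching}

\begin{lem}\label{norm}
There is a unit $u\in\Q G$ with $\varphi_1(h)=u\varphi_2(h)u^{-1}$ for all $h\in H$, and with determinant $1$ in every complex representation of $G$.
\end{lem}

\begin{proof}
The quotient $z=z_1z_2^{-1}$ is a $1$-cocycle of $\Gamma$ with values in the central units of $\Q G_0$. It suffices to find a central unit $u$ of $\Q G_0$ with $z(\gamma)=u\cdot(\gamma u)^{-1}$ and with the stated determinants. We will have $u^p=1$.

Note first that $N$ is central in $G_0$ and lies in its commutator subgroup. So an irreducible representation of $G_0$ on which $N$ acts nontrivially has degree divisible by $p$. On such a representation, any central $u$ with $u^p=1$ has determinant $1$. We now construct $u$ separately on three factors of $\Q G$.

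\emph{The factor $(1-\widehat Q)\widehat N_0$.} Here $z=1$, and we take $u=1$.

\emph{The factor $(1-\widehat Q)(1-\widehat N_0)$.} Here $z$ is the image of the cocycle $n_1-n_2$ with values in $\Fun(\Omega_1\times\Omega_2,N_0)$. This module has no first cohomology, which gives $u$. The determinants are $1$ by the observation above.

\emph{The factor $\widehat Q$.} This factor is $\Q P$. Let $f$ run through the primitive idempotents of $\Q[M_0]$. Then $z$ takes values in the $\Gamma$-module $\prod_fM_0f$, which is central in $\Q P_0$. Each $M_0f$ has order at most $p$, so the stabilizer of $f$ acts trivially on it.

Suppose that $\gamma$ fixes $f$. We claim that $z_2(\gamma)f=n(\gamma)f$ for a trivialization $n$ on $\langle\gamma\rangle$. If $ff'=f$ for some $f'\in\Omega_2$, we take $n=n_2(-)(f')$. Otherwise $N_0f=\{f\}$, and any $n$ will do. By Lemma \ref{local} we get $z(\gamma)f=f$. Shapiro's lemma now provides $u\in\prod_fM_0f$, and we can take $uf=f$ whenever $\Gamma$ fixes $f$.

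It remains to consider an irreducible representation of $P$ on which $N$ acts trivially. The characters of $M_0/N$ occurring in it form one $\Gamma$-orbit and have equal multiplicities. Let $\lambda$ be one of them, with stabilizer $\Delta$. If $\Delta=\Gamma$, then $u$ acts as the identity. Otherwise, use that $z(\gamma)$ acts as $m(\gamma)$, which is $\Gamma$-invariant modulo $N$. The eigenvalues of $u$ along the orbit are then $\lambda(u)\rho(\gamma)$, $\gamma\in\Gamma/\Delta$, for a homomorphism $\rho\colon\Gamma/\Delta\to\C^\times$. Their product is $1$, since $\lambda(u)^p=1$ and $\Gamma/\Delta$ is a nontrivial abelian $p$-group of odd order.
\end{proof}

\begin{prop}\label{patch}
One can write $u=u_1^{-1}u_2$ with $u_i\in(\Lambda_iG)^\times$. The map
$$\varphi(h)=u_1\varphi_1(h)u_1^{-1}=u_2\varphi_2(h)u_2^{-1}$$
is an isomorphism $\Z H\to\Z G$.
\end{prop}

\begin{proof}
We use strong approximation \cite[Theorem 7.12]{PR94}. It says that if no simple factor of a semisimple $\Q$-algebra is a totally definite quaternion algebra, then its elements of reduced norm $1$ are dense among the finite adelic elements of reduced norm $1$. This applies to $\Q G$. Indeed, $|G|$ is odd, so every simple factor other than $\Q$ has totally complex center.

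By Lemma \ref{norm}, $u$ has reduced norm $1$. So there is $u_1\in\Q G$ which is a unit of $\Z_\ell G$ for all primes $\ell\ne q$, and for which $u_2=u_1u$ is a unit of $\Z_qG$. Then $u_i\in(\Lambda_iG)^\times$. The map $\varphi$ carries $\Lambda_iH$ onto $\Lambda_iG$ for both $i$, and $\Lambda_1\cap\Lambda_2=\Z$.
\end{proof}

Together with Proposition \ref{noniso}, this proves Corollary \ref{cor}(iv).

\section{The equivalence away from $q$}\label{away}

\subsection{Compatible equivalences}

\begin{defi}
Let $G'$ be a section. An equivalence $\Psi$ from a direct factor of $\Sp^k_{G'}$ to a direct factor of $\Sp^k_{H'}$ is \emph{compatible} if for every proper $\Delta<\Gamma$ there is a natural equivalence
$$\res_{H'_\Delta}\Psi\simeq\iota^*\res_{G'_\Delta},$$
where $\iota$ is admissible. By Lemma \ref{adm}, the choice of $\iota$ does not matter.
\end{defi}

\begin{lem}\label{induced}
Let $N_0\le L\le G'$, and assume that $L$ does not map onto $\Gamma$. Let $\iota\colon L_c\to L$ be the restriction of an admissible isomorphism. Suppose that $f\in\Burn^c(L)\otimes k$ and $\iota^*f$ satisfy the hypothesis of Lemma \ref{indlem}. Then
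$$\ind_L^{G'}X\longmapsto\ind_{L_c}^{H'}\iota^*X,\qquad X\in f\Sp_L^k,$$
is a compatible $t$-exact equivalence between the corresponding direct factors.
\end{lem}

\begin{proof}
Only compatibility needs an argument. By transitivity of induction, it suffices to compare $\ind X$ and $\ind\iota^*X$ for a $G'_{\Delta'}$-spectrum $X$, with $\Delta'$ proper. The double coset formula writes both restrictions to $\Delta$ as sums indexed by $\Gamma/(\Delta+\Delta')$. Each summand is a conjugation, followed by restriction to $\Delta\cap\Delta'$, followed by induction to $\Delta$. By Lemma \ref{adm}, each of these three functors commutes with $\iota^*$.
\end{proof}

In our applications, $\iota^*f$ is given by the same formula as $f$. This is because $\iota$ is the identity on $G'_0$ and commutes with the maps to $B$.

\subsection{Spectra supported on $p$-subgroups}

For a section $G'$, let $\varepsilon_p\in\Burn(G')\otimes\Lambda_1$ be the idempotent belonging to the set of $p$-subgroups.

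\begin{lem}\label{psub}
There is a compatible $t$-exact equivalence $\varepsilon_p\Sp_{G'}^{\Lambda_1}\simeq\varepsilon_p\Sp_{H'}^{\Lambda_1}$.
\end{lem}

\begin{proof}
We use induction on $|Q'|$. If $Q'=1$, we take $\mu^*$ for the isomorphism $\mu\colon P'_c\to P'$. By Lemma \ref{local}, over a proper subgroup of $\Gamma$ this isomorphism differs from an admissible one by conjugation by an element of $M_0$. So $\mu^*$ is compatible.

Now let $Q'\neq1$, and let $Y$ be its center, which is elementary abelian. Two $p$-subgroups with the same image in $G'/Y$ are conjugate under $Y$. For a $p$-subgroup $K$ we have $N_Y(K)=C_Y(K)$. So Lemma \ref{inflem} identifies the factor $\varepsilon_pe_Y$ with $\varepsilon_p\Sp^{\Lambda_1}_{G'/Y}$, and likewise for $H'$. This identification commutes with restriction to $\Delta$ and with $\iota^*$. The induction hypothesis thus takes care of this factor.

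For $J<Y$ of index $q$, consider the idempotent $\varepsilon_p(e_J-e_Y)$ for the group $N_{G'}(J)$. Its mark at a $p$-subgroup $K$ is $\widehat{C_J(K)}-\widehat{C_Y(K)}$. We have $Y=C_Y(K)\times[Y,K]$. So each subgroup of index $q$ in $C_Y(K)$ equals $C_J(K)$ for exactly one $K$-invariant $J$, and the other $K$-invariant $J$ contain $C_Y(K)$.

Hence, as $J$ runs through the $K$-invariant subgroups of index $q$, these marks are orthogonal and have sum $1-\widehat{C_Y(K)}$. Thus the factor $\varepsilon_p(1-e_Y)$ is a product of factors as in Lemma \ref{indlem}, one for each orbit of subgroups $J$. By Lemma \ref{stab}(i), Lemma \ref{induced} applies to each of them.
\end{proof}

\subsection{All spectra}

\begin{prop}\label{psi1}
There is a compatible $t$-exact equivalence $\Psi_1\colon\Sp_G^{\Lambda_1}\to\Sp_H^{\Lambda_1}$. It restricts to an equivalence of free spectra, and $\pi_0\Psi_1X\cong\varphi_1^*\pi_0X$ naturally for free $X$.
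\end{prop}

\begin{proof}
The groups $G$ and $H$ have the same orbits on the subgroups $U\le Q$. Both categories split into one factor for each orbit, supported on the subgroups $K$ with $K\cap Q$ conjugate to $U$. By Lemma \ref{indlem}, this factor is induced from the factor of $\Sp^{\Lambda_1}_{N_G(U)}$ supported on the $K$ with $K\cap Q=U$. If $N_G(U)$ does not map onto $\Gamma$, we apply Lemma \ref{induced}.

Suppose that $N_G(U)$ maps onto $\Gamma$. After conjugating $U$, we may assume that $N_G(U)=N_Q(U)\rtimes N_P(U)$. Then $G'=N_G(U)/U$ is a section. Lemma \ref{inflem} identifies our factor with $\varepsilon_p\Sp^{\Lambda_1}_{G'}$, and we apply Lemma \ref{psub}. The induction and inflation functors used here commute with $\iota^*$. They also commute with restriction to $\Delta$, since $N_G(U)$ maps onto $\Gamma$. So the resulting equivalence is compatible.

The free spectra lie in the factor $U=1$, and by (a) every step of the construction preserves and reflects them. On free spectra, the proof of Lemma \ref{psub} splits off exactly the idempotents $f_J$ of case (1) in Section \ref{rings}, and it uses $\mu^*$ on what remains. The last claim therefore follows from \eqref{modules}.
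\end{proof}

\section{The equivalence at $q$}\label{atq}

Call a subgroup of $G$ or $H$ \emph{large} if its image in $B$ contains $Z$, and \emph{small} otherwise. Over $\Lambda_2$, any conjugation invariant condition on the image of a subgroup modulo $Q$ defines an idempotent. So $\Sp_G^{\Lambda_2}$ is the product of a small factor and a large factor, and the same holds for $H$ and over $\Q$.

\begin{lem}\label{small}
If $K$ is small and $w$ normalizes $K$, then $\langle K,w\rangle$ does not map onto $\Gamma$.
\end{lem}

\begin{proof}
The commutator subgroup of $\langle K,w\rangle$ lies in $K$. Now apply Lemma \ref{frattini}.
\end{proof}

\subsection{Small subgroups}

\begin{lem}\label{smalleq}
There is a compatible $t$-exact equivalence between the small factors of $\Sp^{\Lambda_2}_G$ and $\Sp^{\Lambda_2}_H$. It restricts to an equivalence of free spectra, where it induces $\varphi_2^*$ on $\pi_0$.
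\end{lem}

\begin{proof}
For $\Delta<\Gamma$ proper, let $\varepsilon_\Delta$ be the idempotent belonging to the small subgroups with image $\Delta$. By Lemma \ref{small}, the small factor is the product of the factors $\varepsilon_\Delta$. Fix $\Delta$, and put $Y=N^\Delta$ and $Y_0=N_0^\Delta$. These are normal subgroups of $G$ which are central in $G_\Delta$.

\emph{The factor $\varepsilon_\Delta(1-e_{Y_0})$.} Let $J<Y$ have index $p$ and not contain $Y_0$. The idempotent $\varepsilon_\Delta(e_J-e_Y)$ for the group $N_G(J)$ has mark $\widehat J-\widehat Y$ at each small subgroup with image $\Delta$. As $J$ varies, these marks are orthogonal with sum $1-\widehat Y_0$. By Lemma \ref{stab}(ii), we can apply Lemma \ref{induced} to each orbit of such $J$.

\emph{The factor $\varepsilon_\Delta e_{Y_0}$.} Choose an admissible $\iota\colon H_\Delta\to G_\Delta$, and let $L\le G\times H$ be its graph. Let $D$ be the normalizer of $L$ in
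$$\{(g,h)\in G\times H\mid g\equiv h\bmod N_0\}.$$
By Lemma \ref{adm}, both projections $D\to G$ and $D\to H$ are surjective. Their kernels are $1\times Y_0$ and $Y_0\times1$, and both kernels centralize $L$.

Let $\cK$ be the set of subgroups of $L$ which are small and have image $\Delta$. The group $L$ contains the normal Sylow $q$-subgroup of $D$, so $\varepsilon_\cK$ is defined over $\Lambda_2$. A member of $\cK$ is determined by its image under either projection. We apply Lemma \ref{inflem} to both projections. It identifies the factors $\varepsilon_\Delta e_{Y_0}$ for $G$ and for $H$ with the same category, namely that of all $X'\in\varepsilon_\cK\Sp_D^{\Lambda_2}$ such that $Y_0\times Y_0$ acts trivially on every $\pi_*\Phi^KX'$.

To check compatibility, let $\Delta'$ be proper. If $\Delta\not\le\Delta'$, both restrictions to $\Delta'$ vanish. Otherwise $\iota$ extends to an admissible isomorphism over $\Delta'$, by Lemma \ref{adm}. The graph of this extension is a subgroup of $D$. The restriction of $X'$ to it is identified with both of the restrictions that we have to compare.

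Free spectra occur only for $\Delta=0$. In that case the idempotents $\widehat J-\widehat Y$ are those of case (2) in Section \ref{rings}, and $D$ induces the equality $G/N_0=H/N_0$. So the last claim follows from \eqref{modules}.
\end{proof}

\subsection{Rational comparison and large subgroups}

Over $\Q$, every conjugacy class of subgroups defines an idempotent. By (b), $\Sp_G^\Q$ is then the category of module spectra over the semisimple algebra $\prod_{(K)}\Q[W_GK]$. Functors between such categories which preserve colimits are given by graded bimodules.

\begin{lem}\label{unique}
Any two compatible equivalences between the small factors of $\Sp_G^\Q$ and $\Sp_H^\Q$ are naturally equivalent.
\end{lem}

\begin{proof}
They differ by an autoequivalence $\Theta$ with $\res_{G_\Delta}\Theta\simeq\res_{G_\Delta}$ for all proper $\Delta$. Extend scalars to $\C$, and let $X$ be a compact object of the small factor. For $K$ small and $w\in N_G(K)$, the trace of $w$ on $\pi_n\Phi^KX$ depends only on the restriction of $X$ to $\langle K,w\rangle$. By Lemma \ref{small}, the objects $X$ and $\Theta X$ have the same traces. So they are equivalent.

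Applying this to the simple modules shows that the bimodule of $\Theta$ is isomorphic over $\C$ to the identity bimodule. By the Noether--Deuring theorem, the same holds over $\Q$.
\end{proof}

\begin{prop}\label{psi2}
There is a $t$-exact equivalence $\Psi_2\colon\Sp_G^{\Lambda_2}\to\Sp_H^{\Lambda_2}$ which is rationally equivalent to $\Psi_1$. It restricts to an equivalence of free spectra, and $\pi_0\Psi_2X\cong\varphi_2^*\pi_0X$ naturally for free $X$.
\end{prop}

\begin{proof}
Every small subgroup lies over a proper subgroup of $\Gamma$, and admissible isomorphisms preserve smallness. By compatibility, $\Psi_1$ therefore identifies the rational large factors. Hence it also identifies the rational small factors. On the small factors we define $\Psi_2$ by Lemma \ref{smalleq}. It agrees rationally with $\Psi_1$ by Lemma \ref{unique}.

Let $K$ be large and $U=K\cap Q$. An element of $Q$ normalizing $K$ gives an element of $N_Q(U)/U$ fixed by $K$, and so by $Z$. By \eqref{fpf} it lies in $U$. Hence $W_GK$ is a $p$-group. In particular, no large subgroup is normal of index $q$ in another one. So the conjugacy class of $K$ defines an idempotent over $\Lambda_2$.

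By (b), the large factor consists of the modules over $\prod_{(K)}\bS_{(q)}[W_GK]$, with $K$ large. The ring $\pi_0$ of this ring spectrum is $R=\prod_{(K)}\Lambda_2[W_GK]$. It is a maximal order, because $q$ does not divide the orders of the groups. The same holds for $H$, with a maximal order $R'$.

On the rational large factors, $\Psi_1$ is given by an invertible bimodule in degree zero. Choose a full $(R',R)$-lattice $T$ in it. A faithful lattice over a maximal order is a projective generator \cite[\S21]{Rei75}, so $T$ is one over $R'$. Its endomorphism ring is an order containing $R$, and hence equals $R$.

Moreover, $T$ is projective as a bimodule, since $R'\otimes R^{\mathrm{op}}$ is again a product of group rings of $p$-groups over $\Lambda_2$. Lifting an idempotent, we obtain a bimodule spectrum with homotopy groups $\pi_*\bS_{(q)}\otimes T$. It is a finitely generated projective generator on one side, with endomorphism ring spectrum the ring acting on the other side. So it defines a $t$-exact equivalence of the large factors which lifts $\Psi_1$. We take this as $\Psi_2$ on the large factors.
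\end{proof}

\section{Proof of the main theorem}\label{final}

The groups $G$ and $H$ have the same order $p^aq^b$, and they are not isomorphic by Proposition \ref{noniso}. The arithmetic square for $\Z=\Lambda_1\times_\Q\Lambda_2$ gives a pullback of $\infty$-categories
$$\Sp_G\simeq\Sp_G^{\Lambda_1}\times_{\Sp_G^\Q}\Sp_G^{\Lambda_2},$$
and similarly for $H$. By Propositions \ref{psi1} and \ref{psi2}, there is a natural equivalence from the rationalization of $\Psi_2$ to that of $\Psi_1$. The rational free spectra form a direct factor. On this factor the two functors are $\varphi_2^*$ and $\varphi_1^*$, and we choose the natural equivalence there to be multiplication by the unit $u$ of Lemma \ref{norm}.

These data define an equivalence $\Psi\colon\Sp_G\to\Sp_H$. A $G$-spectrum is connective, or free, if and only if both of its localizations are. So $\Psi$ is $t$-exact, and it restricts to a $t$-exact equivalence between $\bS[G]$-modules and $\bS[H]$-modules. Such an equivalence preserves projective modules. Hence $\Psi(\Sigma_+^\infty G)$ is a projective $\bS[H]$-module.

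By construction and Proposition \ref{patch}, its zeroth homotopy group is
$$\Lambda_1G\cap u\Lambda_2G=u_1^{-1}\Z G,$$
with $H$ acting through $\varphi_1$. Multiplication by $u_1$ identifies this module with $\varphi^*\Z G$, which is free of rank one over $\Z H$. A generator now gives an equivalence $\Sigma^\infty_+H\simeq\Psi(\Sigma_+^\infty G)$. This proves Theorem \ref{main}.

Corollary \ref{cor} follows, since the heart of $\Sp_G$ is the category of Mackey functors and the endomorphism ring spectrum of $\Sigma^\infty_+G$ is $\bS[G]$. \qed

\end{document}
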